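# The Komlós–Major–Tusnády rate for locally contracting random dynamical systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gelfert and Salcedo proved the strong law, the central limit theorem and the law of the iterated logarithm for proximal, locally contracting random dynamical systems on a compact metric space. Under the same hypotheses we couple the ergodic sums, from every starting point, to a Brownian motion with error $O(\log n)$ and exponential tails. This rate is optimal, and it improves the known rate $O((\log n)^2)$ even for uniform contractions. An almost sure version holds without proximality. The main tool is a causal correction of the Skorokhod embedding, which gives a Komlós–Major–Tusnády theorem for martingales.

## 1. Introduction

### 1.1 Setting

Let $(M,D)$ be a compact metric space. Let $\mu$ be a Borel probability measure on the continuous self-maps of $M$, with the uniform metric. Take i.i.d. maps $f_1,f_2,\dots$ with law $\mu$, and for $h:M\to\mathbb R$ put
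$$f^n=f_n\circ\dots\circ f_1,\qquad X^x_n=f^n(x),\qquad S_n^x=\sum_{k<n}h(X^x_k).$$
A *word of length $n$* is a composition of $n$ maps from $\operatorname{supp}\mu$. We use the following conditions.

- **(LC)** There is $q\in(0,1)$ such that, for every $x$, almost surely some neighbourhood $U$ of $x$ satisfies $\operatorname{diam}f^n(U)\le q^n$ for all $n\ge1$.
- **(P)** For all $x,y$ and $\varepsilon>0$, some word $w$ satisfies $D(wx,wy)<\varepsilon$.
- **(WP)** For all $x,y$ and $\varepsilon>0$, some words $w,w'$ of equal length satisfy $D(wx,w'y)<\varepsilon$.

Clearly (P) implies (WP). We call $h$ *Dini* if its modulus of continuity $\omega$ satisfies $\int_0^1\omega(t)\,dt/t<\infty$, or equivalently $\sum_n\omega(q^n)<\infty$. Hölder functions are Dini.

### 1.2 Previous results

Gelfert and Salcedo [GS, Theorem 1.6] proved that (LC) and (P) imply the strong law, the CLT and the LIL for Hölder $h$ and every $x$. Their theorem has no error term. Salcedo [Sa] later proved concentration inequalities and an almost sure CLT. Szarek and Zdunik [SZ] had proved a CLT for minimal systems on the circle. For Lipschitz maps with negative Lyapunov exponents and a moment condition, Barrientos and Malicet [BM] obtained a spectral gap and the resulting limit theorems.

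For i.i.d. sums with exponential moments, Komlós, Major and Tusnády [KMT] obtained the optimal Brownian approximation, with error $O(\log n)$. For dependent sums, the best results I know are these.

- Merlevède and Rio [MR] obtain $O(\log n)$ for bounded functionals of irreducible, geometrically ergodic chains. Our chains are typically not irreducible.
- Berkes, Liu and Wu [BLW] and Cuny, Dedecker and Merlevède [CDM1] obtain $o(n^{1/p})$ when coupling coefficients decay at a sufficiently high polynomial rate.
- For bounded observables with exponentially decaying coupling coefficients, the rate is $O((\log n)^2)$ [CDM2, Theorem 1]. The same rate is known for expanding maps [CDKM] and for products of random matrices with compactly supported law [CDM2].

To my knowledge, the rate $O(\log n)$ for general Hölder observables was not known even for the two maps $x/2$ and $(x+1)/2$.

### 1.3 New results

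Brownian motions are standard and may be defined on an extension of the probability space.

**Theorem A.** *Assume (LC) and (WP), and let $h$ be Dini. Then the stationary measure $\nu$ is unique, and the limit $\sigma^2=\lim n^{-1}\int\mathbb E(S^x_n-n\nu(h))^2\,d\nu(x)$ exists.*

*(i) There are $C,c>0$ such that for every $x\in M$ there is a Brownian motion $B$ with*
$$\mathbb P\Big(\max_{k\le n}|S_k^x-k\nu(h)-\sigma B_k|>C\log n+t\Big)\le Ce^{-ct}\qquad(n\ge1,\ t\ge0).\tag{1}$$
*In particular, $S_n^x=n\nu(h)+\sigma B_n+O(\log n)$ almost surely.*

*(ii) If $\sigma>0$, then every coupling with a Brownian motion satisfies*
$$\liminf_{n\to\infty}\frac{\max_{k\le n}|S_k^x-k\nu(h)-\sigma B_k|}{\log n}\ge\frac{\sigma^2}{8\|h-\nu(h)\|_\infty}\quad\text{a.s.}$$

Theorem A contains [GS, Theorem 1.6]. It also gives Strassen's functional LIL, and the functional CLT with Prokhorov rate $O(n^{-1/2}\log n)$ uniformly in $x$. The maps need only be continuous, and convergence to equilibrium may be as slow as any decreasing summable sequence (§7.1).

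Proximality can be dropped altogether.

**Theorem B.** *Assume only (LC), and let $h$ be Dini. There are distinct ergodic stationary measures $\nu_1,\dots,\nu_s$ and numbers $\sigma_1,\dots,\sigma_s\ge0$ with the following property. For every $x$ there are a random index $J$ and a Brownian motion $B$ independent of $J$ such that*
$$S_n^x=n\nu_J(h)+\sigma_JB_n+O(\log n)\quad\text{a.s.}$$

By Malicet [Ma, Theorem A], (LC) holds for every random walk by circle homeomorphisms with no common invariant probability measure. Theorem B therefore applies to all such walks.

Both theorems rest on a result for martingales. We write $\langle Z\rangle$ for the predictable quadratic variation.

**Theorem C.** *Let $(\xi_k)_{k\ge0}$ be a process in a standard Borel space, with natural filtration $(\mathcal F_k)$. Let $Z$ be an $(\mathcal F_k)$-martingale with $Z_0=0$ and $|Z_k-Z_{k-1}|\le K$. Suppose that, for some $\sigma>0$, all $k<l$ and all $p\ge2$,*
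$$\mathbb E\Big[\big|\langle Z\rangle_l-\langle Z\rangle_k-\sigma^2(l-k)\big|^p\,\Big|\,\mathcal F_k\Big]\le\big(K^2p(l-k)\big)^{p/2}.\tag{2}$$
*Then there is a Brownian motion $B$, independent of $\xi_0$, such that*
$$\mathbb P\Big(\max_{k\le n}|Z_k-\sigma B_k|>C\log n+t\Big)\le Ce^{-ct}\qquad(n\ge1,\ t\ge0).$$
*The constants depend only on $K$ and $\sigma$.*

In §7 we also deduce the rate $O(\log n)$ for Gibbs measures and for compactly supported random matrix products.

**Method.** Skorokhod's embedding writes $Z_n=W(T_n)$. Comparing this with $W(\sigma^2n)$ costs about $n^{1/4}$. We instead build a different Brownian motion from stochastic integrals against $W$, whose integrands spread each error of the clock $T$ over all future scales.

Adapted random isometries preserve Wiener measure; see Üstünel and Zakai [UZ]. Couplings through martingale embeddings appear in [EMZ]. The new ingredients are the operator of §2.1 and the estimate in Lemma 2.2.

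Throughout, $C$ and $c$ denote positive constants that may change from line to line.

## 2. Correcting a random clock

Given $0=t_0\le t_1\le\cdots$, put $v_k=t_k-t_{k-1}-1$, so that $v_k\ge-1$. For $n\ge1$ and $j\ge0$ let $n_j=\max(n+1-2^j,0)$, and call $\{k:n_{j+1}<k\le n_j\}$ the *$j$-th window*. The windows partition $\{1,\dots,n\}$. The $j$-th has at most $2^j$ elements and is empty if $2^j>n$. Define
$$m_j=\max_{n_{j+1}\le k\le n_j}\Big|\sum_{n_{j+1}<i\le k}v_i\Big|,\qquad Q_n=1+\sum_{j\ge0}\frac{m_j^2}{2^j+m_j}.$$

**Theorem 2.1.** *Let $W$ be a $(\mathcal G_t)$-Brownian motion, and let $0=T_0\le T_1\le\cdots$ be finite stopping times. Define $Q_n$ using $t_k=T_k$. There is a Brownian motion $B$, independent of $\mathcal G_0$, such that*
$$\mathbb E\exp\big(\lambda(B_n-W(T_n))-C_0\lambda^2Q_n\big)\le1\qquad(n\ge1,\ \lambda\in\mathbb R),$$
*where $C_0$ is an absolute constant.*

All constants in this section are absolute.

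### 2.1 A causal contraction

For $x\in\mathbb R$ and $\varphi\in L^2(\mathbb R)$ set
$$H_x\varphi(u)=\frac1{u-x}\int_x^u\varphi\quad(u>x),\qquad V_x\varphi=(\varphi-H_x\varphi)\mathbf 1_{(x,\infty)}.$$
The operator $V_x$ is bounded by Hardy's inequality. Its adjoint is
$$V_x^*\beta(u)=\Big(\beta(u)-\int_u^\infty\frac{\beta(r)}{r-x}\,dr\Big)\mathbf 1_{u>x}.$$
On $L^2(x,\infty)$, the three operators $H_x^*H_x$, $H_xH_x^*$ and $H_x+H_x^*$ all have kernel $1/(\max(u,r)-x)$. This gives the classical identity [BHS]
$$V_x^*V_x=V_xV_x^*=\text{multiplication by }\mathbf 1_{(x,\infty)}.\tag{3}$$

Put $x_k=k+v_k$. For $\varphi\in L^2(0,\infty)$, extended by zero, define
$$\varphi_0=\varphi,\qquad\varphi_k=V_k^*V_{x_k}\varphi_{k-1},$$
$$\mathcal U\varphi(t)=\varphi_{k-1}(k-1+t-t_{k-1})\quad\text{for }t_{k-1}<t\le t_k,$$
and $\mathcal U\varphi=0$ elsewhere. Thus step $k$ uses the part of $\varphi_{k-1}$ on $(k-1,x_k]$, and converts the rest into a function $\varphi_k$ supported on $(k,\infty)$.

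By (3),
$$\|\varphi_k\|_2^2+\int_{t_{k-1}}^{t_k}(\mathcal U\varphi)^2\le\|\varphi_{k-1}\|_2^2,\tag{4}$$
with equality if $V_{x_k}\varphi_{k-1}$ vanishes on $(-\infty,k]$. Hence $\mathcal U$ is a linear contraction of $L^2(0,\infty)$, and
$$\int_{t_k}^\infty(\mathcal U\varphi)^2\le\|\varphi_k\|_2^2.\tag{5}$$

**Lemma 2.2.** *The function $u_n=\mathcal U\mathbf 1_{(0,n]}$ satisfies*
$$\|u_n-\mathbf 1_{(0,t_n]}\|_2^2+\big(n-\|u_n\|_2^2\big)\le C_0Q_n.$$

*Proof.* Write $Q=Q_n$ and $\varphi=\mathbf 1_{(0,n]}$. Let $j_0$ be the least integer with $2^{j_0}\ge100Q$, and let $\kappa=n_{j_0}$. We follow $\varphi_k$ closely for $k\le\kappa$, and use (5) afterwards.

*Step 1: the large windows.* Let $j\ge j_0$ and $L=2^j$. From $m_j^2/(L+m_j)\le Q\le L/100$ we get first $m_j\le L$, and then $m_j\le\sqrt{2QL}\le L/7$. Therefore, with $b_j=2^{-j/2}m_j$,
$$\sum_{j\ge j_0}2^{-j}m_j\le1,\qquad\sum_{j\ge j_0}b_j^2\le2Q.\tag{6}$$
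In the $j$-th window we have $|v_k|\le2m_j$ and $|v_k|\le v_k+2$. So in that window
$$\max(k,x_k)\le n-L/2,\qquad\sum_k|v_k|\le3L,\qquad\sum_k(t_k-t_{k-1})\le2L.\tag{7}$$

*Step 2: a recursion.* Let $\Phi:\mathbb R\to\mathbb R$ be bounded, measurable and constant on $(-\infty,n]$. For $x,y<n$ put
$$A_{x,y}\Phi(u)=\int_{\max(u,n)}^\infty\frac{\Phi(r)-H_x\Phi(r)}{(r-x)(r-y)}\,dr.$$
This function is again bounded and constant on $(-\infty,n]$. Define
$$\Phi_0=\mathbf 1_{(-\infty,n]},\qquad\Phi_k=\Phi_{k-1}+v_kA_{x_k,k}\Phi_{k-1}\quad(k\le\kappa).$$
We claim that, for $k\le\kappa$, we have $\varphi_k=\Phi_k\mathbf 1_{(k,\infty)}$ almost everywhere, and equality holds in (4).

Assume the formula for $k-1$, and let $\beta=V_{x_k}\varphi_{k-1}$. Since $k-1\le x_k<n$, the function $\beta$ vanishes on $(-\infty,n]$ and equals $\Phi_{k-1}-H_{x_k}\Phi_{k-1}$ on $(n,\infty)$. This gives equality in (4). By (3),
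$$\Phi_{k-1}(u)=\beta(u)-\int_{\max(u,n)}^\infty\frac{\beta(r)}{r-x_k}\,dr$$
for almost every $u>x_k$. Both sides are constant on $(-\infty,n]$, so this holds for almost every real $u$. For $u>k$, the value $\varphi_k(u)$ is the same expression with $r-k$ in the denominator. The claim follows from
$$\frac1{r-x_k}-\frac1{r-k}=\frac{v_k}{(r-x_k)(r-k)}.$$

*Step 3: summation by parts.* Fix $j\ge j_0$, and put $L=2^j$ and $w(u)=1/(L+(u-n)_+)$. If $x,y\le n-L/2$ and $r\ge n$, then $r-x$ and $r-y$ are at least $(L+r-n)/2$. Also
$$|\partial_xH_x\Phi(r)|=\frac{|H_x\Phi(r)-\Phi(x)|}{r-x}\le\frac{2\|\Phi\|_\infty}{r-x}.$$
Consequently, for such $x,y$,
$$|A_{x,y}\Phi|\le8\|\Phi\|_\infty w,\qquad|\partial_xA_{x,y}\Phi|+|\partial_yA_{x,y}\Phi|\le C\|\Phi\|_\infty\frac wL.\tag{8}$$

Let $a=n_{j+1}$ and $N=\|\Phi_a\|_\infty$. In the window, (8) gives $\|\Phi_k-\Phi_{k-1}\|_\infty\le8|v_k|\,\|\Phi_{k-1}\|_\infty/L$. By (7), $\|\Phi_k\|_\infty\le e^{24}N$ there.

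Put $G_k=A_{x_k,k}\Phi_{k-1}$. For indices in the window, (8) now gives
$$|G_k|\le CNw,\qquad|G_{k+1}-G_k|\le CNw\,\frac{1+|v_k|+|v_{k+1}|}L.$$
By (7), the differences sum over the window to at most $CNw$. Summation by parts yields
$$|\Phi_k-\Phi_a|=\Big|\sum_{a<i\le k}v_iG_i\Big|\le CNm_jw\qquad(a\le k\le n_j).$$
In particular, $\|\Phi_{n_j}\|_\infty\le(1+C2^{-j}m_j)\|\Phi_{n_{j+1}}\|_\infty$. By (6), $N\le C$ in every window with $j\ge j_0$. Adding the contributions of the windows, we obtain
$$|\Phi_k(u)-\Phi_0(u)|\le C\sum_{i\ge j}\frac{2^{i/2}b_i}{2^i+(u-n)_+}\qquad(k\le n_j,\ j\ge j_0).\tag{9}$$

*Step 4: the $L^2$ bounds.* For $k\le\kappa$, the function $u_n$ equals the constant $\Phi_{k-1}(n)$ on $(t_{k-1},t_k]$. By (7), (9), Young's convolution inequality and (6),
$$\int_0^{t_\kappa}(u_n-1)^2\le C\sum_{j\ge j_0}\Big(\sum_{i\ge j}2^{-(i-j)/2}b_i\Big)^2\le CQ.\tag{10}$$
Next split $(n,\infty)$ into the sets $2^l\le u-n<2^{l+1}$, $l\in\mathbb Z$. Since $n-\kappa\le200Q$, the same estimates give
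$$\|\varphi_\kappa\|_2^2\le C(n-\kappa)+C\sum_{l\in\mathbb Z}\Big(\sum_{i\ge j_0}2^{-|i-l|/2}b_i\Big)^2\le CQ.\tag{11}$$
The inequality $m\le L+2m^2/(L+m)$ gives
$$t_n-t_\kappa\le\sum_{j<j_0}(2^j+m_j)\le CQ.\tag{12}$$
By (5) and (10)–(12),
$$\|u_n-\mathbf 1_{(0,t_n]}\|_2^2\le\int_0^{t_\kappa}(u_n-1)^2+2\|\varphi_\kappa\|_2^2+2(t_n-t_\kappa)\le CQ.$$
Finally, equality in (4) for $k\le\kappa$ gives
$$n-\|u_n\|_2^2\le n-\int_0^{t_\kappa}u_n^2=\|\varphi_\kappa\|_2^2\le CQ.\qquad\blacksquare$$

### 2.2 Proof of Theorem 2.1

Construct $\mathcal U$ with $t_k=T_k$. On $(T_{k-1},T_k]$, the explicit formulas make $u_n(t)$ a Borel function of $t,T_1,\dots,T_{k-1}$. Hence $u_n$ is predictable.

Since $\mathcal U$ is a contraction, the random matrix
$$R(m,n)=\min(m,n)-\langle u_m,u_n\rangle_{L^2}$$
is positive semidefinite. Let $(\zeta_n)$ be, conditionally on $\mathcal G_\infty$, a centred Gaussian sequence with covariance $R$. Define
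$$B_n=\int_0^\infty u_n\,dW+\zeta_n.$$

Take a finite linear combination $\varphi=\sum\theta_n\mathbf 1_{(0,n]}$. Integrating out $\zeta$ gives
$$\mathbb E\big[e^{i\sum\theta_nB_n}\,\big|\,\mathcal G_0\big]=e^{-\|\varphi\|_2^2/2}\,\mathbb E\Big[\exp\Big(i\!\int\mathcal U\varphi\,dW+\tfrac12\|\mathcal U\varphi\|_2^2\Big)\,\Big|\,\mathcal G_0\Big]=e^{-\|\varphi\|_2^2/2}.$$
The last equality holds because the exponential local martingale is bounded, as $\|\mathcal U\varphi\|_2\le\|\varphi\|_2$. Thus $(B_n)$ is a Brownian motion sampled at the integers, independent of $\mathcal G_0$. Fill in the other times with independent Brownian bridges.

We have
$$B_n-W(T_n)=\int(u_n-\mathbf 1_{(0,T_n]})\,dW+\zeta_n.$$
Integrating out $\zeta_n$ and using the exponential supermartingale, we get
$$\mathbb E\exp\Big(\lambda(B_n-W(T_n))-\tfrac{\lambda^2}2\big(\|u_n-\mathbf 1_{(0,T_n]}\|_2^2+R(n,n)\big)\Big)\le1.$$
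Lemma 2.2 completes the proof. $\blacksquare$

## 3. Proof of Theorem C

Rescale so that $\sigma=1$. By the transfer theorem [Ka, Theorem 6.10], it suffices to construct $B$ together with a copy of $(\xi_k)$.

**The embedding.** We use the standard randomized Skorokhod embedding. Every centred law on $[-K,K]$ is a mixture of centred laws on sets $\{a,b\}$ with $-K\le a\le0\le b\le K$. The mixing measure depends measurably on the law [Ka, Lemma 14.4].

Take $\xi_0$, a Brownian motion $W$ and uniform variables $\alpha_k,\alpha_k'$, all independent. Suppose that $\xi_0,\dots,\xi_{k-1}$ and $T_{k-1}$ have been constructed.

1. Use $\alpha_k$ to draw $(a,b)$ from the mixing measure of the conditional law of $Z_k-Z_{k-1}$.
2. Let $T_k$ be the first time $t\ge T_{k-1}$ with $W(t)-W(T_{k-1})\in\{a,b\}$.
3. Use $\alpha'_k$ to draw $\xi_k$ from its conditional law given $\xi_0,\dots,\xi_{k-1}$ and $Z_k-Z_{k-1}=W(T_k)-W(T_{k-1})$.

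Then $(\xi_k)$ has the correct law and $Z_k=W(T_k)$. The $T_k$ are stopping times for the filtration $(\mathcal G_t)$ of $W$, enlarged at time $0$ by $\xi_0$ and all the uniform variables.

Let $\mathcal H_k$ be generated by $\xi_0$, by $(\alpha_i,\alpha_i',T_i)_{i\le k}$, and by $W$ stopped at $T_k$. By the strong Markov property, the future of $\xi$ has the same conditional law given $\mathcal H_k$ as given $\mathcal F_k$. So (2) holds with $\mathcal H_k$ in place of $\mathcal F_k$. Moreover, $\tau_k=T_k-T_{k-1}$ satisfies
$$\mathbb E[\tau_k\mid\mathcal H_{k-1}]=\langle Z\rangle_k-\langle Z\rangle_{k-1},$$
and $\tau_k$ is at most the exit time from $[-K,K]$ of a Brownian motion independent of $\mathcal H_{k-1}$.

**The clock.** Write
$$v_k=\big(\tau_k-\mathbb E[\tau_k\mid\mathcal H_{k-1}]\big)+\big(\langle Z\rangle_k-\langle Z\rangle_{k-1}-1\big).$$
Fix $n$, consider the $j$-th window, and condition on $\mathcal H_{n_{j+1}}$.

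The first terms are martingale differences. The exit time has an exponential moment, so their conditional Laplace transforms are at most $e^{C\lambda^2}$ for $|\lambda|\le c$. By Doob's inequality, their partial sums in the window exceed $z$ in absolute value with probability at most $2\exp(-cz^2/(2^j+z))$.

For the second terms, split each partial sum into dyadic blocks, at most one of each length. There are at most $2^{j-i}$ blocks of length $2^i$. By (2), for $p\ge4$ the maximal partial sum has conditional $L^p$ norm at most
$$\sum_{i\le j}2^{(j-i)/p}K\sqrt{p\,2^i}\le C\sqrt{p\,2^j}.$$
Its tail is therefore at most $C\exp(-cz^2/2^j)$.

Combining the two bounds,
$$\mathbb P(m_j>z\mid\mathcal H_{n_{j+1}})\le C\exp\Big(-\frac{cz^2}{2^j+z}\Big).$$
The function $z^2/(2^j+z)$ increases in $z$. Hence, for some $c_1>0$,
$$\mathbb E\Big[\exp\Big(\frac{c_1m_j^2}{2^j+m_j}\Big)\,\Big|\,\mathcal H_{n_{j+1}}\Big]\le C.$$
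The variable $m_j$ is $\mathcal H_{n_j}$-measurable, and there are at most $1+\log_2n$ nonempty windows. Successive conditioning gives $\mathbb Ee^{c_1Q_n}\le Cn^C$.

**Conclusion.** Take $B$ from Theorem 2.1, and choose $\lambda>0$ with $4C_0\lambda^2=c_1$. By Cauchy–Schwarz and Theorem 2.1 with parameter $\pm2\lambda$,
$$\mathbb Ee^{\pm\lambda(B_k-Z_k)}\le\big(\mathbb Ee^{4C_0\lambda^2Q_k}\big)^{1/2}\le Ck^C.$$
Sum over $k\le n$ and apply Markov's inequality. $\blacksquare$

## 4. Markov chains with a summable coupling

**Theorem 4.1.** *Let $P$ be a Markov kernel on a standard Borel space, with invariant probability $\nu$. Let $h$ be bounded and measurable, with $\nu(h)=0$. Suppose there is a Markov chain $(X_n,Y_n)$ whose transition from $(x,y)$ has marginals $P(x,\cdot)$ and $P(y,\cdot)$, and such that*
$$\delta_n:=\sup_{x,y}\mathbb E_{x,y}|h(X_n)-h(Y_n)|\quad\text{satisfies}\quad\sum_n\delta_n<\infty.$$
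*Put $S_n=\sum_{k<n}h(X_k)$. Then $\sigma^2=\lim n^{-1}\mathbb E_\nu S_n^2$ exists, and (1) holds for every initial law, with constants independent of that law.*

The work is to verify (2) when the $\delta_n$ are merely summable.

*Proof.* Write $\|\cdot\|$ for the supremum norm, and put
$$S_nu=\sum_{k<n}u(X_k),\qquad\|F\|_*=\sup_x\sup_{p\ge2}p^{-1/2}\|F\|_{L^p(\mathbb P_x)}.$$
By the Markov property, a bound on $\|F\|_*$ also holds for time shifts of $F$, conditionally on the past. We use two standard facts.

*Azuma's inequality.* If martingale differences satisfy $\mathbb E[|d_k|^p\mid\mathcal F_{k-1}]\le(a\sqrt p)^p$ for all $p\ge2$, then $\|d_1+\dots+d_n\|_p\le Ca\sqrt{pn}$. Indeed, their conditional Laplace transforms are at most $e^{C\lambda^2a^2}$. In particular, for bounded $u$,
$$\|S_n(u-Pu)\|_*\le C\|u\|\sqrt n.\tag{13}$$

*Kac's moment bound.* If $u\ge0$ and $\sup_x\mathbb E_xS_nu\le a$, where $n\le\infty$, then $\mathbb E_x(S_nu)^r\le r!\,a^r$ for all integers $r\ge1$. To see this, expand the power, order the indices and condition successively.

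*Step 1: the martingale.* The sequence $\delta_n$ is nonincreasing by the Markov property, and $\|P^nh\|\le\delta_n$. So $g=\sum_{n\ge0}P^nh$ is bounded and $h=g-Pg$. Gordin's decomposition reads
$$S_n=Z_n+g(X_0)-g(X_n),\qquad Z_n=\sum_{k=1}^n\big(g(X_k)-Pg(X_{k-1})\big).\tag{14}$$
Put $\Gamma(u,u')=P(uu')-Pu\cdot Pu'$. Then $\langle Z\rangle_n=S_n\Gamma(g,g)$, and the limit $\sigma^2$ exists and equals $\nu(\Gamma(g,g))$.

Suppose $\sigma=0$, and start $Y$ with law $\nu$. Its martingale vanishes, so
$$\sup_n|S_n|\le2\|g\|+\sum_k|h(X_k)-h(Y_k)|.$$
Kac's bound for the pair chain gives (1).

Now suppose $\sigma>0$. By Theorem C and (14), it suffices to show that
$$\|S_n(\Gamma(g,g)-\sigma^2)\|_*\le C\sqrt n.\tag{15}$$
With $g_j=\sum_{2^j\le l<2^{j+1}}P^lh$, we have the uniformly convergent expansion
$$\Gamma(g,g)=(P-I)(g^2)+h^2+2\sum_{j\ge0}hg_j.$$
Since $\|P^n(h^2)-\nu(h^2)\|\le2\|h\|\delta_n$, the function $h^2-\nu(h^2)$ has the form $u-Pu$ with $u$ bounded. So (13) handles the first two terms after centring.

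Put
$$\varepsilon_j=2^j\delta_{2^j},\qquad\eta_j=\varepsilon_j^{1/4}\sum_{i\ge j}2^{-(i-j)/4}\varepsilon_i^{3/4}\ge\varepsilon_j.$$
We have $\sum\varepsilon_j<\infty$ by Cauchy condensation. Also $\sum\eta_j<\infty$, because $\varepsilon_j^{1/4}\varepsilon_i^{3/4}\le\varepsilon_j+\varepsilon_i$. Hence (15) follows once we prove, uniformly in $j$,
$$\|S_n\psi_j\|_*\le C\eta_j\sqrt n,\qquad\text{where }\psi_j=hg_j-\nu(hg_j).\tag{16}$$
Fix $j$ and put $N=2^j$. Note that $\|g_j\|\le\varepsilon_j$ and $\|g_j-Pg_j\|\le2\varepsilon_j/N$.

*Step 2: times $n\le N$.* We have the identities
$$hg_j=(I-P)(gg_j)+\Gamma(g,g_j)+Pg\cdot(Pg_j-g_j),\tag{17}$$
$$\Gamma(g_j,g_j)=(P-I)(g_j^2)+(g_j-Pg_j)(g_j+Pg_j).$$
The second gives $\mathbb E_xS_N\Gamma(g_j,g_j)\le5\varepsilon_j^2$. By Kac's bound, $\|(S_N\Gamma(g_j,g_j))^{1/2}\|_*\le C\varepsilon_j$. By Cauchy–Schwarz,
$$|S_n\Gamma(g,g_j)|\le\|g\|\sqrt n\,\big(S_N\Gamma(g_j,g_j)\big)^{1/2}.$$
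The first term in (17) is covered by (13), and the third contributes at most $2\|g\|\varepsilon_j$. Thus $\|S_n(hg_j)\|_*\le C\varepsilon_j\sqrt n$. The constant $n\nu(hg_j)=\mathbb E_\nu S_n(hg_j)$ obeys the same bound, so
$$\|S_n\psi_j\|_*\le C\varepsilon_j\sqrt n\qquad(n\le N).\tag{18}$$

*Step 3: means at longer times.* For $i\ge j$ let $\theta_i=\sup_x|\mathbb E_xS_{2^i}\psi_j|$. Put $n=2^i$ and $\Delta_m=h(X_m)-h(Y_m)$. We have
$$\mathbb E_xS_n(hg_j)=\sum_{k<n}\ \sum_{N\le l<2N}\mathbb E_x[h(X_k)h(X_{k+l})].$$
Each coordinate is a $P$-chain in the filtration of the pair. Therefore
$$\mathbb E_xS_n\psi_j-\mathbb E_yS_n\psi_j=\sum_{k<n}\mathbb E_{x,y}[\Delta_kg_j(Y_k)]+\sum_{N\le m<3n}\mathbb E_{x,y}[\Delta_m\Lambda_m],$$
where $\Lambda_m$ is the sum of $h(X_k)$ over $0\le k<n$ with $m-2N<k\le m-N$.

The first sum is at most $C\varepsilon_j$ in absolute value. By (13), $\mathbb E\Lambda_m^4\le CN^2$. Since $\Lambda_m$ is known at time $m-N$, we get $\mathbb E[|\Delta_m|\Lambda_m^4]\le C\delta_NN^2$. Hölder's inequality gives
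$$\mathbb E|\Delta_m\Lambda_m|\le(\mathbb E|\Delta_m|)^{3/4}\big(\mathbb E[|\Delta_m|\Lambda_m^4]\big)^{1/4}\le C\delta_m^{3/4}\varepsilon_j^{1/4}2^{j/4}.$$
Sum over $m$ in dyadic ranges and integrate in $y$ against $\nu$. This yields
$$\theta_i\le C\varepsilon_j+C\varepsilon_j^{1/4}\sum_{l=j}^i2^{(j+l)/4}\varepsilon_l^{3/4},\qquad\text{and hence}\qquad\sum_{i\ge j}2^{-i/2}\theta_i\le C\eta_j.\tag{19}$$

*Step 4: all times.* We use a dyadic martingale decomposition, as in [PUW]. Let $n=2^r\ge N$. For $j\le i\le r$, cut $[0,n)$ into intervals $[a,a+2^i)$ and put
$$R_i=\sum_a\mathbb E\Big[\sum_{a\le k<a+2^i}\psi_j(X_k)\,\Big|\,X_0,\dots,X_a\Big].$$
Then
$$S_n\psi_j=(S_n\psi_j-R_j)+\sum_{i=j}^{r-1}(R_i-R_{i+1})+R_r.$$
The first term is a sum of $n/N$ martingale differences. By (18), they satisfy the hypothesis of Azuma's inequality with constant $C\varepsilon_j\sqrt N$. Each $R_i-R_{i+1}$ is a sum of $n/2^{i+1}$ martingale differences bounded by $4\theta_i$. Finally, $|R_r|\le\theta_r$. By (19),
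$$\|S_n\psi_j\|_*\le C\sqrt n\Big(\varepsilon_j+\sum_{i\ge j}2^{-i/2}\theta_i\Big)\le C\eta_j\sqrt n.$$
Together with (18), this proves (16) for all powers of two. The binary expansion of $n$ gives the general case. $\blacksquare$

## 5. Proof of Theorem A

For an open set $U$ let
$$\rho(U)=\inf\{n\ge1:\operatorname{diam}f^n(U)>q^n\}.$$
By (LC) and monotone convergence, $\mathbb P(\rho(U)=\infty)\to1$ as a ball $U$ shrinks to its centre. Fix a finite open cover $U_1,\dots,U_m$ of $M$ with $\mathbb P(\rho(U_a)=\infty)\ge\frac12$ for all $a$. Choose $r>0$ so that any two points at distance less than $r$ lie in a common $U_a$.

Let $(f_k')$ be an independent copy of $(f_k)$, and let $(e_k)$ be independent fair bits. Define
$$X_k=f_k(X_{k-1}),\qquad Y_k=\begin{cases}f_k(Y_{k-1})&\text{if }D(X_{k-1},Y_{k-1})<r\text{ or }e_k=0,\\ f_k'(Y_{k-1})&\text{otherwise.}\end{cases}$$
This is a Markov coupling of the kind required in Theorem 4.1.

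The next lemma refines the restart argument of [GS, Theorem 1.4]. Here the supremum is inside the sum, and only (WP) is assumed.

**Lemma 5.1.** *The numbers $\bar\delta_n=\sup_{x,y}\mathbb E_{x,y}\,\omega(D(X_n,Y_n))$ are summable.*

*Proof.* Let $t$ be the first time $n\ge0$ at which $D(X_n,Y_n)<r$. The function
$$(x,y)\mapsto\mathbb P\big(D(f^nx,f'^ny)<r\text{ for some }n\le N\big)$$
is lower semicontinuous and increases with $N$. By (WP), it is eventually positive at each point. By compactness, it is at least some $\kappa>0$ everywhere, for some $N$. Requiring $e_1=\dots=e_N=1$ shows that $\mathbb P_{x,y}(t\le N)\ge2^{-N}\kappa$.

Choose $n_0\ge1$ with $q^{n_0}<r$. Put $N_1=N+n_0$ and
$$G=\{t\le N,\ e_{t+1}=\dots=e_{t+n_0}=0\}.$$
On $G$, let $U_a$ be the first set of the cover containing $X_t$ and $Y_t$. Let $\rho$ be $\rho(U_a)$ computed from $f_{t+1},f_{t+2},\dots$. Define a stopping time by $\tau=\max(N_1,t+\rho)$ on $G$, and $\tau=N_1$ off $G$. It has three properties, uniformly in $x,y$.

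1. If $N_1\le n<\tau$, then $D(X_n,Y_n)\le q^{n-N}$. Indeed, both coordinates use the same maps between times $t$ and $n$. The bits ensure this for $n_0$ steps, and afterwards the distance is at most $q^{n_0}<r$.
2. We have $\mathbb P_{x,y}(\tau=\infty)\ge2^{-N-n_0-1}\kappa=:2\beta$.
3. For $k>N_1$ we have $\mathbb P_{x,y}(\tau=k)\le p_k:=\sum_a\sum_{s=0}^N\mathbb P(\rho(U_a)=k-s)$, and $\sum_kp_k<\infty$.

Choose $N_2\ge N_1$ with $\sum_{k>N_2}p_k\le\beta$. The sequence $\bar\delta_n$ is nonincreasing. The strong Markov property at $\tau$ therefore gives, for $n\ge N_2$,
$$\bar\delta_n\le\omega(q^{n-N})+(1-2\beta)\bar\delta_{n-N_2}+\sum_{N_2<k\le n}p_k\bar\delta_{n-k}.$$
Summing, we get $\sum_{n\le l}\bar\delta_n\le C+(1-\beta)\sum_{n\le l}\bar\delta_n$ for every $l$. $\blacksquare$

**Part (i).** A stationary measure exists by compactness. Lemma 5.1, applied to Lipschitz observables, shows that it is unique. Now apply Theorem 4.1 to $h-\nu(h)$, using $\delta_n\le\bar\delta_n$. This also covers a random starting point independent of the maps.

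**Part (ii).** This is the classical Erdős–Rényi argument. Let
$$A=\|h-\nu(h)\|_\infty,\qquad\ell=\Big\lceil\frac{\sigma^2}{4A^2}\log n\Big\rceil.$$
Consider $\lfloor n/\ell\rfloor$ disjoint integer intervals of length $\ell$ in $[0,n]$. For large $n$, the increments of $B$ over them independently exceed $\sqrt{\ell\log n}$, each with probability at least $n^{-3/5}$. By Borel–Cantelli, almost surely at least one does so for every large $n$.

Over that interval, $S_k^x-k\nu(h)$ changes by at most $A\ell$. Hence
$$2\max_{k\le n}|S_k^x-k\nu(h)-\sigma B_k|\ge\sigma\sqrt{\ell\log n}-A\ell\ge\frac{\sigma^2}{4A}\log n-A.\qquad\blacksquare$$

## 6. Proof of Theorem B

Call a nonempty closed set *$d$-invariant* if every word of length $d$ maps it into itself. We use two known results.

- **Malicet** [Ma, Propositions 4.8 and 4.14]; see also [BM, §1.5]. Assume (LC), and suppose that there is no $l$ for which two disjoint $l$-invariant sets exist. Then the stationary measure is unique, and the law of $X^x_n$ converges weakly to it for every $x$.
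- **Goldstein** [Go]. If two laws on $\mathbb R^{\mathbb N}$ agree on the tail $\sigma$-field, they admit a coupling under which the two sequences almost surely coincide from some index on.

*Step 1: decomposition.* The cover $U_1,\dots,U_m$ of §5 requires only (LC). Distinct minimal $d$-invariant sets are disjoint, hence at positive distance. Each $U_a$ contracts with positive probability, so it meets at most one of them. Their number is thus at most $m$, for every $d$.

Choose $d$ maximizing this number, and denote the minimal sets by $A_1,\dots,A_b$. By maximality, each $A_j$ contains exactly one minimal $dl$-invariant set, for every $l$. So Malicet's result applies to the $d$-step system on $A_j$. Let $\pi_j$ be its stationary measure, and fix $z_j\in\operatorname{supp}\pi_j$.

*Step 2: orbits starting in $A_j$.* On $M^{d-1}\times A_j$, with the maximum metric, consider the random map
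$$(x_1,\dots,x_d)\mapsto(f^1x_d,\dots,f^dx_d)$$
and the Dini observable $h(x_1)+\dots+h(x_d)$. This system inherits (LC).

It also satisfies (WP). By Malicet's result, two last coordinates can be brought arbitrarily close to $z_j$ in the same number of steps. One further fixed map then makes all coordinates close.

Theorem A and Brownian scaling give constants $a_j$ and $s_j\ge0$ such that, for every $z\in A_j$ and a suitable Brownian motion,
$$S_n^z=na_j+s_jB_n+O(\log n)\quad\text{a.s.}\tag{20}$$
Times not divisible by $d$ are covered because $h$ is bounded and $B_{n+1}-B_n=O(\sqrt{\log n})$ almost surely.

Let $P$ be the one-step kernel. The stationary measure $d^{-1}\sum_{k<d}\pi_jP^k$ charges $A_j$, so some ergodic stationary measure $\nu$ does too. The skew product is ergodic for $\mu^{\mathbb N}\otimes\nu$. Under this measure $S_n/n\to\nu(h)$, and the invariant function
$$\limsup_n\frac{S_n-n\nu(h)}{\sqrt{2n\log\log n}}$$
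equals a constant $\sigma(\nu)$. By (20), $(a_j,s_j)=(\nu(h),\sigma(\nu))$. Choose one such $\nu$ for each $j$. The distinct measures chosen are $\nu_1,\dots,\nu_s$, and we set $\sigma_i=\sigma(\nu_i)$.

*Step 3: arbitrary starting points.* Fix $\eta>0$, and choose open neighbourhoods $O_j$ of $z_j$ with $\mathbb P(\rho(O_j)=\infty)\ge1-\eta$.

For any point, the closure of its images under words of length divisible by $d$ is $d$-invariant. It therefore contains some $A_j$. By the compactness argument in Lemma 5.1, the chain $(X^x_{dn})$ hits $\bigcup_jO_j$ within a bounded time, with probability bounded below uniformly in $x$. So it hits this set almost surely.

Apply the strong Markov property at the hitting time, and let $\eta\to0$. Almost surely there are $t\ge0$ and $j$ such that
$$D\big(X^x_{t+n},\,f_{t+n}\circ\dots\circ f_{t+1}(z_j)\big)\le q^n\qquad\text{for all }n\ge1.$$
Enumerate the pairs $(t,j)$, and let $E_{t,j}$ be the event that $(t,j)$ is the first pair with this property. On $E_{t,j}$, the sum $S_n^x$ differs by $O(1)$ from the $n$-th sum along the orbit of $z_j$ under the shifted maps. By (20), there is a Brownian motion $B^{t,j}$ with
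$$S^x_n=na_j+s_jB^{t,j}_n+O(\log n)\quad\text{a.s. on }E_{t,j}.$$

*Step 4: a single Brownian motion.* Condition on an event $E_{t,j}$ of positive probability. The law of the increments of $B^{t,j}$ is then absolutely continuous with respect to the i.i.d. standard Gaussian law. By Kolmogorov's zero–one law, the two laws agree on the tail $\sigma$-field.

Apply Goldstein's theorem on each $E_{t,j}$. We obtain a sequence which, conditionally on each of these events, is i.i.d. standard Gaussian and eventually equals the increments of $B^{t,j}$. Its partial sums extend to a Brownian motion $B$ independent of the partition, with $B_n-B_n^{t,j}=O(1)$ on $E_{t,j}$. On $E_{t,j}$, let $J$ be the index of the measure chosen for $A_j$. $\blacksquare$

## 7. An example and further consequences

### 7.1 The hypotheses allow slow mixing

Let $1=a_1\ge a_2\ge\cdots$ be summable. Take $M=\{-1,1\}^{\mathbb N}$ with $D(x,y)=2^{-\min\{i:x_i\ne y_i\}}$. The random map prepends a symbol to $x$. That symbol is $1$ or $-1$ with probability $\frac14$ each, and is $x_k$ with probability $(a_k-a_{k+1})/2$.

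Property (P) is clear. By Borel–Cantelli, almost surely there is $\ell$ such that, for every $n$, any index copied at step $n$ is less than $n+\ell$. Cylinders of length $\ell$ are then mapped by $f^n$ into cylinders of length $n+\ell$. So (LC) holds.

For $h(x)=x_1$, symmetry gives $\nu(h)=0$. Starting from $x=(1,1,\dots)$, all coordinates keep a nonnegative mean, and so $\mathbb Eh(X_n^x)\ge a_n/2$. Thus Theorem A covers systems with no spectral gap on any Hölder space.

### 7.2 Derivative cocycles and matrix products

Suppose the maps $f_i$ depend continuously on an i.i.d. parameter in a compact metric space $I$, and satisfy (LC) and (P). The maps $(i,x)\mapsto(i',f_ix)$ of $I\times M$, with $i'$ random, satisfy (P), and they satisfy (LC) with rate $\sqrt q$. So (1) holds for the sums $\sum_{k\le n}h(i_k,X^x_{k-1})$, for every Dini function $h$ on $I\times M$.

This covers $\log|(f^n)'(x)|$ for a finite proximal family of $C^{1+\beta}$ circle diffeomorphisms with no common invariant measure.

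It also covers $\log\|g_n\cdots g_1v\|$, for unit vectors $v$ and i.i.d. matrices whose law is compactly supported in $GL_d(\mathbb R)$, strongly irreducible, and has a simple top Lyapunov exponent. In that case (LC) and (P) hold on projective space [GS, Lemma 2.1].

### 7.3 Gibbs measures

**Corollary 7.1.** *Let $T$ be a mixing one-sided subshift of finite type, $\nu$ the Gibbs measure of a Hölder potential, and $h$ a Hölder function. Under $\nu$ there are $\sigma\ge0$ and a Brownian motion $B$ with*
$$\sum_{k<n}h\circ T^k=n\nu(h)+\sigma B_n+O(\log n)\quad\text{a.s.}$$
*In particular, this holds for Hölder observables of the doubling map with Lebesgue measure.*

*Proof.* Assume $\nu(h)=0$. The normalized transfer operator $P$ is a Markov kernel with a spectral gap on Hölder functions [PP, Theorem 2.2]. If $y$ has law $\nu$ and $Y_k=T^ky$, then $(Y_n,Y_{n-1},\dots,Y_0)$ is a stationary $P$-chain.

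The functions $g$ and $\Gamma(g,g)$ of §4 are Hölder. Hence $\Gamma(g,g)-\sigma^2=u-Pu$ with $u$ bounded. If $\sigma=0$, the sums are bounded by (14). Otherwise (13) verifies (2), and Theorem C applies to the reversed chain.

Let $N_j=2^{2^j}$. Apply Theorem C to each reversed block $(Y_{N_j},\dots,Y_{N_{j-1}})$, using independent auxiliary randomness. This gives standard Gaussian vectors $(\gamma_k)_{N_{j-1}<k\le N_j}$. By Borel–Cantelli, the partial sums of $h(Y_k)-\sigma\gamma_k$ within block $j$ are almost surely $O(2^j)$, in either direction.

The $j$-th vector is independent of $Y_{N_j}$. All later vectors are functions of $Y_{N_j}$ and their own auxiliary randomness. So the $\gamma_k$ are i.i.d. For $N_{j-1}<n\le N_j$, the total error is $O(\sum_{i\le j}2^i)=O(\log n)$. $\blacksquare$
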